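\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\Cox{\hfill$\Box$\medskip}
\def\pf{\noindent Proof: }
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\N{{\bf N}}
\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\cP{{\cal P}}
\def\cT{{\cal T}}
\def\ee{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\LE}{LE}

\begin{document}

\begin{center}
{\large\bf HOW MUCH OF THE UNIFORM SPANNING FOREST\\ HANGS FROM ONE VERTEX}\\[1ex]
Running Head: THE PAST OF A VERTEX
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf ABSTRACT:}
The origin separates a finite tree, called its past, from infinity in the uniform spanning forest of $\Z^d$. In every dimension $d\ge2$ the law of the past, rescaled and normalized, is shown to converge to an infinite measure on compact trees mapped into $\R^d$. This gives the tails of its height, volume and radius up to a factor $1+o(1)$. When $d\ge4$ the limit is the excursion measure of the Brownian tree with Brownian labels, and the constants in the tails are identified. In these dimensions the whole component of the origin converges to the infinite Brownian tree in the local spatial Gromov--Hausdorff--Prokhorov topology.

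\section{Introduction}

Let $d\ge2$. The {\em uniform spanning forest} of $\Z^d$ is the weak limit of uniform spanning trees of large boxes. Pemantle (1991) constructed it and showed that it is a tree with one end when $d\le4$. For $d\ge5$ he showed that it has infinitely many components, and that $v$ and $w$ lie in the same one with probability comparable to $|v-w|^{4-d}$. Benjamini, Lyons, Peres and Schramm (2001) proved that these components also have one end. Each vertex $x$ therefore starts a unique infinite self-avoiding path $\gamma^x$ in the forest, its {\em future}, and the {\em past} $\cP(x)=\{y:x\in\gamma^y\}$ is a finite tree. Write $\gamma=\gamma^0$ and $\cP=\cP(0)$. The {\em depth} of $x\in\cP$ is its tree distance from $0$. The {\em height} $h(\cP)$ is the greatest depth, the {\em volume} $|\cP|$ is the number of vertices, and the {\em radius} $\rad(\cP)$ is the greatest Euclidean norm of a vertex.

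The purpose of this paper is to replace the statement that $\cP$ is finite by a limit theorem in every dimension, and to find the shape of the components when $d\ge4$. The limit theorem has the following consequence. For $d=2,3$, with $\beta$ the growth exponent of loop-erased random walk, there are constants $c_i\in(0,\infty)$ such that
\begin{equation}\label{low}
\P(h(\cP)>t)\sim c_1t^{(\beta-d)/\beta},\quad
\P(|\cP|>t)\sim c_2t^{(\beta-d)/d},\quad
\P(\rad(\cP)>t)\sim c_3t^{\beta-d}.
\end{equation}
For $d\ge4$, put $L(t)=\log t$ if $d=4$ and $L(t)=1$ if $d\ge5$. Then
\begin{equation}\label{high}
\begin{gathered}
\P(h(\cP)>t)\sim\frac{2\alpha}{\kappa}\,\frac{L(t)^{1/3}}{t},\qquad
\P(|\cP|>t)\sim\sqrt{\frac{2\alpha}{\pi\kappa}}\;\frac{L(\sqrt t)^{1/6}}{\sqrt t},\\
\P(\rad(\cP)>t)\sim\frac{v(0)}{d\kappa}\,\frac{L(t^2)^{2/3}}{t^2}.
\end{gathered}
\end{equation}
Here $\alpha$ and $\kappa$ are the constants in the laws of large numbers for the length and capacity of loop-erased random walk, and $v$ is the maximal nonnegative solution of $\Delta v=v^2$ in the unit ball.

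The orders of magnitude have been studied before. Lyons, Morris and Schramm (2008) bounded the tail of the radius by a power. For $d\ge5$, Hutchcroft (2020) found all three tails up to constants, improving on Bhupatiraju, Hanson and J\'arai (2017). For $d=4$, Hutchcroft and Sousi (2023) found the first two up to constants and the third up to a factor $(\log t)^{o(1)}$, whose removal they left open. Li, Liu and Shiraishi (2026) determined the exponents for $d=3$. None of these works gives an asymptotic equivalence.

As for the components, Sun and Wu (2013) sharpened Pemantle's two-point bounds to an asymptotic formula, and van der Hofstad (2006) conjectured a super-Brownian limit for $d\ge5$. The closest result is due to Liu (2026), who proved that for $d=4$ the tree seen from the origin converges to the infinite Brownian tree in a Gromov-weak topology. That topology does not see long branches of small volume, so it does not control heights or radii. Liu leaves the Hausdorff version open and states the case $d\ge5$ as an expectation. Both are proved here. This gives van der Hofstad's conjecture for the space-time occupation measure; its version at fixed tree distances is not proved.

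Section~\ref{ground} fixes the scales and lists the results that are quoted. The main tool is developed in section~\ref{hit}: in every dimension, the futures of a sparse Poisson set are quickly hit by a random walk. This excludes long branches of small volume with no logarithmic loss. Section~\ref{branch} computes the moments of the past for $d\ge4$. It follows the plan used by Liu, in which Wilson's method is run backwards and a negligible set of vertices is discarded; the role of capacity as an attachment rate goes back to Peres and Revelle (2004) and Schweinsberg (2009). The theorems are stated and proved in section~\ref{shape}. For $d\le3$ they rest on the known scaling limits of the whole tree.

\section{Wilson's method, scales and spatial trees}\label{ground}

Constants $c,C$ depend only on $d$ and on parameters that are being held fixed. The letters $X,Y$ denote simple random walks (SRW), and $X[i,j]$ denotes a piece of a path or its range. Let $\ell_0$ be the time of the last visit to $X_0$, and $\ell_{i+1}$ the time of the last visit to $X_{\ell_i+1}$. The {\em loop-erasure} is $\LE(X)=(X_{\ell_0},X_{\ell_1},\ldots)$. For $d\ge3$ the {\em capacity} of a finite set is $\capa(A)=\sum_{x\in A}\P_x(X[1,\infty)\cap A=\emptyset)$. It is monotone, subadditive and at most $C(1+\mathrm{diam}\,A)^{d-2}$. Decomposing at the last visit to $A$ gives
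\begin{equation}\label{late}
\P_x(X[i,\infty)\cap A\ne\emptyset)\le C\capa(A)\,i^{1-d/2}.
\end{equation}

For a set $M$ of vertices let $S(M)$ be the union of their futures. Suppose $M$ is independent of the forest, and nonempty if $d=2$. {\em Wilson's method} (Wilson 1996; Benjamini et al.\ 2001) says that, given $M$ and the futures of its points, the future of $y$ up to its first vertex in $S(M)$ has the law of $\LE(Y[0,\tau])$. Here $Y$ is a SRW from $y$ and $\tau\le\infty$ is its hitting time of $S(M)$. The case of infinite $M$ follows from the finite case by exhaustion.

Translation invariance gives the {\em mass transport} identity
\begin{equation}\label{mt}
\E\sum_{x\in\cP\text{ of depth }i}g(\cP,x)=\E\,g(\cP(\gamma_i)-\gamma_i,\,-\gamma_i),\qquad g\ge0.
\end{equation}
The function $g$ may also depend on the rest of the forest and on an independent stationary marking, translated in the same way. In particular, the expected number of vertices of depth $i$ with a given translation-covariant property is the probability that $0$ has the property.

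Four facts about loop-erased walk will be quoted. In (A)--(C), $\gamma=\LE(X)$.
\begin{itemize}
\item[(A)] For $d\ge4$ there is $\alpha\in(0,\infty)$ with $\ell_m/(mL(m)^{1/3})\to1/\alpha$ in probability (Lawler 1991, section 7.7; for the constant when $d=4$, Lawler, Sun and Wu 2019; see also Liu 2026).
\item[(B)] For $d\ge4$ there is $\kappa\in(0,\infty)$ with $\capa(\gamma[0,m])/(mL(m)^{-2/3})\to\kappa$ in probability (Markering 2026).
\item[(C)] For $d=4$ and large $m$, $\E\capa(X[0,m])\le Cm/\log m$ (Asselah, Schapira and Sousi 2019) and $\E\#\{i:\ell_i\le m\}\le Cm(\log m)^{-1/3}$ (Lawler 1995). Call $i$ a {\em cut time} if $X[0,i]\cap X[i+1,\infty)=\emptyset$. If $u\ge m(\log m)^{-6}$, then $[m-u,m]$ contains no cut time with probability at most $C\log\log m/\log m$ (Lawler 1991, Lemma 7.7.4).
\item[(D)] For $d=2,3$, the number of steps $\gamma$ takes to leave the ball of radius $R\ge1$ exceeds $tR^\beta$ with probability at most $Ce^{-ct}$. Here $\beta=5/4$ if $d=2$ (Barlow and Masson 2010; Lawler 2014) and $1<\beta\le5/3$ if $d=3$ (Shiraishi 2018; Li and Shiraishi 2019).
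\end{itemize}

To each real tree distance $n\ge2$ attach a Euclidean distance $r=r(n)$ and a volume $V=V(n)$, and for $d\ge4$ a capacity $U=U(n)$:
\[
\begin{array}{llll}
r=n^{1/\beta},&&V=r^d&(d\le3),\\[.5ex]
r^2=nL(n)^{1/3}/\alpha,&U=\kappa nL(n)^{-2/3},&V=r^2U&(d\ge4).
\end{array}
\]
Let $N=N(n)=\lceil r^2\rceil$. The function $V$ is increasing and regularly varying with an index $\nu\in(1,3)$. The functions $r/\sqrt n$, $V/r^2$ and $n^3/V$ are nondecreasing. For $d\ge3$, $V$ is comparable to $N^2/\sum_{i\le N}i^{1-d/2}$.

A {\em spatial tree} $T$ is a compact real tree with a root $o$, a finite measure $\mu$ and a continuous {\em label} map $\phi:T\to\R^d$ with $\phi(o)=0$. To define $\dist(T,T')$, embed both trees isometrically in one metric space and choose a correspondence that pairs the roots. Add the Prokhorov distance between the measures to the supremum of $d(x,x')+|\phi(x)-\phi'(x')|$ over corresponding points, and take the infimum over all choices. This is the spatial Gromov--Hausdorff--Prokhorov metric of Barlow, Croydon and Kumagai (2017). For locally compact trees the {\em local metric} is $\int_0^\infty e^{-R}\min(1,\dist(T_R,T'_R))\,dR$, where $T_R$ is the ball of radius $R$ about the root. The height $h(T)$, the mass $|T|=\mu(T)$ and the radius $\rad(T)=\max|\phi|$ are Lipschitz for $\dist$. Let $\|T\|$ be the largest of the three.

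A subtree of the forest is {\em rescaled} by giving each edge length $1/n$, giving each vertex mass $1/V$, and labelling $x$ by $x/r$, linearly along edges. The fifth quoted fact is this.
\begin{itemize}
\item[(E)] For $d=2,3$, as $n\to\infty$ the rescaled spanning tree rooted at $0$ converges in law, for the local metric, to a complete, locally compact tree $\cT$ with one end and nonzero measure. For $d=2$ see Barlow, Croydon and Kumagai (2017, 2021) and Holden and Sun (2018). For $d=3$ this was proved along dyadic scales by Angel, Croydon, Hern\'andez-Torres and Shiraishi (2021); the extension to all scales is in section 1.1 of Hern\'andez-Torres, Li and Shiraishi (2024).
\end{itemize}

The object of study is the measure
\[
\N_n=\frac{V(n)}{n}\times\text{the law of the rescaled past}.
\]
By (\ref{mt}), each depth carries $\N_n$-integrated mass $1/n$, so
\begin{equation}\label{first}
\N_n(|T|\,;\,h\le K)\le K+1.
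\end{equation}
Write $\N_n\to\N$ if $\N(\|T\|>\ee)<\infty$ for all $\ee>0$ and $\N_nf\to\N f$ for every bounded Lipschitz $f$ that vanishes on some set $\{\|T\|\le\ee\}$. As with ordinary weak convergence, this extends to bounded continuous such $f$. It also gives $\N_n(h>t)\to\N(h>t)$ whenever $t>0$ and $\N(h=t)=0$, and likewise for the mass and radius.

For $d\ge4$ the limit will be the {\em Brownian measure} $\N$. Take four times It\^o's excursion measure, so that excursions higher than $t$ have measure $2/t$. Form the tree coded by the excursion, let $\mu$ be the image of one quarter of Lebesgue measure, and let $\phi$ be Brownian motion indexed by the tree. Every Brownian motion below has covariance $I/d$. The next three properties are standard (Le Gall 1999, Chapters III--V). First,
\begin{equation}\label{tails}
\N(h>t)=2/t,\qquad\N(|T|>t)=\sqrt{2/(\pi t)},\qquad\N(\rad>t)=v(0)/(dt^2).
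\end{equation}

Second, let $x_1,\ldots,x_k\in T$. The $i^{th}$ {\em branch} is the arc to $x_i$ from the subtree spanned by $o,x_1,\ldots,x_{i-1}$. The {\em skeleton} records the length of each branch, the labels along it, and its point of attachment (an earlier branch and a distance along it). Skeletons converge when these data do, the labels uniformly. Under $\N(dT)\mu^{\otimes k}$ the skeleton is built recursively. The first branch starts at the root, and each later one starts at a point chosen by length measure on the earlier ones. Each branch has its length chosen by Lebesgue measure and carries an independent Brownian motion.

Third, under $\N(dT)\mu(dx)$ and given that $x$ has depth $t$, the tree seen from $x$ is a segment of length $t$ with Brownian labels, to which trees are grafted as a Poisson process of intensity $ds\,\N(dT)$. The same construction on a half-line gives the {\em infinite Brownian tree} ${\cal K}$.

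\section{Hitting the futures of a sparse random set}\label{hit}

This section applies to all $d\ge2$. Let $M_n$ be a Poisson process with $1/V(n)$ points per vertex on average, independent of the forest, and coupled so that it grows as $n$ decreases. Put $S_n=S(M_n)$. The aim is to show that all of $\cP$ lies within tree distance about $n$ and Euclidean distance about $r(n)$ of $S_n\cup\{0\}$.

One might fear that futures already drawn could shield a walk from the next ones. The first lemma rests on the observation that a set which shields the walk is itself likely to be hit. The comparison of two continuations in its proof is taken from Lyons, Peres and Schramm (2003).

\begin{lem}\label{once}
There are an integer $b\ge2$ and a constant $c>0$ with the following property for all $n\ge2$. Let the forest, a random set $M$, a copy $M'$ of $M_n$ and a SRW $X$ from $x$ be independent. Given $M$ and the futures of its points, $X[0,bN]$ meets $S(M\cup M')$ with probability at least $c$.
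\end{lem}

\pf If $d=2$, then with probability at least $c$ the set $M'$ has a point within distance $r$ of $x$ and $X[0,bN]$ surrounds that ball. The walk then meets the future of the point.

Let $d\ge3$ and condition throughout on $M$ and its futures. Call the probability in question $p$, and assume $p\le1/8$. Put $H=X[0,bN]$. Give the points of $M'$ independent uniform times in $[0,1]$, and let $S^u$ be the union of the futures of $M$ and of the points with time less than $u$. At most one point of $M'$ is the first whose future meets $H$. The Mecke formula and Wilson's method therefore give
\begin{equation}\label{mecke}
p\ge\frac1V\int_0^1\sum_y\P\big(H\cap S^u=\emptyset,\ H\cap\LE(Y[0,\tau])\ne\emptyset\big)\,du,
\end{equation}
where $Y$ is an independent SRW from $y$ and $\tau$ is its hitting time of $S^u$.

Fix $u$, and let $I$ be the number of pairs $(i,j)\in[1,N]^2$ with $X_i=Y_j$. For such a pair, let $z$ be the earliest vertex along $\LE(Y[0,j])$ that belongs to $X[i,\infty)$. Call the pair {\em successful} if
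\begin{itemize}
\item[(i)] $H$ and $Y[0,j]$ miss $S^u$;
\item[(ii)] no vertex before $z$ on $\LE(Y[0,j])$ belongs to $Y[j,\infty)$;
\item[(iii)] $X[bN,\infty)$ misses $Y[0,j]$.
\end{itemize}
Then $\tau>j$ by (i), $z\in\LE(Y[0,\tau])$ by (ii), and $z\in H$ by (iii). So the event in (\ref{mecke}) occurs.

For fixed $(i,j)$, the measure $\sum_y\P(\,\cdot\,;X_i=Y_j)$ is a probability measure. Under it $X$ is a SRW, and $Y[j,\infty)$ and the reversal of $Y[0,j]$ are two further independent walks from $X_i$. The path $X[0,i]$ followed by the reversal of $Y[0,j]$ is a SRW from $x$ of at most $2N$ steps, independent of $S^u$. Hence (i) fails with probability at most $2p\le1/4$. The continuations $X[i,\infty)$ and $Y[j,\infty)$ are exchangeable given the two initial pieces, so (ii) has probability at least $1/2$. Since $\E\capa(Y[0,j])\le CN^{d/2-1}$, (\ref{late}) shows that (iii) fails with probability at most $C(b-1)^{1-d/2}$. Choose $b$ to make this at most $1/8$.

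The expected number of successful pairs, summed over $y$, is thus at least $N^2/8$. Under the same measures,
\[
\sum_y\E I^2\le4N^2\sum_{0\le i,j\le N}\P_0(X_{i+j}=0)\le CN^2\sum_{i\le N}i^{1-d/2}\le CN^4/V.
\]
By the Cauchy--Schwarz inequality the sum in (\ref{mecke}) is at least $cV$, so $p\ge c$. \Cox

\begin{lem}\label{reach}
Let $D_n$ and $R_n$ be the length and the Euclidean diameter of the part of $\gamma$ up to its first vertex in $S_n$. For every $p$ there is a $C$ such that, for all $n\ge2$ and $t>0$,
\[
\P(D_n>tn\text{ or }R_n>tr(n))\le Ct^{-p}.
\]
\end{lem}

\pf Assume $t\ge1$. The path has the law of $\LE(X[0,\tau])$, where $\tau$ is the hitting time of $S_n$ by an independent SRW $X$ from $0$. Given an integer $k\ge1$, choose $n'$ with $V(n')=kV(n)$. Then $N(n')\le CkN(n)$, and $M_n$ is a union of $k$ independent copies of $M_{n'}$. Cut $X$ into stretches of $bN(n')$ steps. Apply Lemma~\ref{once} to the $i^{th}$ stretch, with the first $i-1$ copies as $M$ and the $i^{th}$ copy as $M'$. This gives $\P(\tau>Ck^2N)\le(1-c)^k$, that is,
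\begin{equation}\label{tau}
\P(\tau>tN)\le Ce^{-c\sqrt t}.
\end{equation}
Since $X[0,tN]$ leaves the ball of radius $tr/2$ with probability at most $Ce^{-ct}$, the bound on $R_n$ follows.

For $d\ge5$ the bound on $D_n$ follows from $D_n\le\tau$ and $N\le Cn$. For $d\le3$, on the event $R_n\le tr$ the length $D_n$ is at most the time $\gamma$ takes to leave the ball of radius $tr$. By (D) this time exceeds $t^{\beta+1}n$ with probability at most $Ce^{-ct}$.

There remains $d=4$, where $n$ may be assumed large. Put $w=\lceil n\rceil$, and let $W$ be the maximum over $s\le w$ of the number of vertices of $\LE(X[s,w])$. I claim that $\E W\le Cn(\log n)^{-1/3}$. Let $u=\lfloor w(\log w)^{-1/2}\rfloor$. By (C), outside an event of probability $C(\log w)^{-1/2}\log\log w$, each interval $[iu,(i+1)u]$ with $1\le i\le w/u$ contains a cut time. Between two cut times in $[s,w]$, the erasures $\LE(X[s,w])$ and $\LE(X[0,\infty))$ agree. So outside that event $W\le\#\{i:\ell_i\le w\}+4u+2$. As $W\le w+1$ always, the claim follows from (C).

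Now cut time into blocks of $w$ steps, and let $W_1,W_2,\ldots$ be the corresponding independent copies of $W$. Consider the vertices of $\LE(X[0,\tau])$ whose last visits fall in a given block contained in $[0,\tau]$. They form an initial segment of $\LE(X[s,e])$, where $e$ is the end of the block and $s$ is the first of these last visits. Hence on $\{\tau\le tN\}$,
\[
D_n\le w+1+\sum_{i\le tN/w}W_i.
\]
The summands are at most $w+1$ and the sum has mean at most $Ctn$. By Chernoff's bound it exceeds $C'tn$ with probability at most $e^{-t}$. Together with (\ref{tau}) this finishes the proof. \Cox

Say that $\cP$ is {\em $t$-covered at scale $n$} if, for every $x\in\cP$, the future of $x$ up to its first vertex in $S_n\cup\{0\}$ has length at most $tn$ and diameter at most $tr(n)$. The next proof passes through finer and finer nets, as in Schramm (2000).

\begin{lem}\label{chain}
For $n\ge2$, $t\ge1$ and $m\ge0$,
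\[
\P(h(\cP)\le m\text{ and $\cP$ is not $t$-covered at scale $n$})\le C(m+1)\,t^{-16}/V(n).
\]
\end{lem}

\pf Let $n_k=2^{-k}n$ for $0\le k\le k_*$, where $2\le n_{k_*}<4$. Put $M^k=M_{n_k}$, $M^{k_*+1}=\Z^d$ and $S^k=S(M^k)$. Call $y\in M^{k+1}\setminus M^k$ {\em bad} if its path to $S^k$ has length more than $t2^{-k/4}n/10$ or diameter more than $t2^{-k/4}r(n)/10$.

Given the forest and $M^k$, the origin is added at the next level with probability at most $C/V(n_k)\le C8^k/V(n)$. Since $r(n_k)\le2^{-k/2}r(n)$, Lemma~\ref{reach} gives
\[
\P(0\text{ is bad})\le\sum_kC8^k(t2^{k/4})^{-16}/V(n)\le Ct^{-16}/V(n).
\]
By (\ref{mt}), $\cP$ contains a bad vertex of depth at most $m$ with probability at most $m+1$ times this.

Suppose $\cP$ contains no bad vertex, and let $x\in\cP$. Let $x_k$ be the first vertex of $\gamma^x$ in $S^k\cup\{0\}$, so that $x_{k_*+1}=x$. If $x_{k+1}\ne x_k$, then $x_{k+1}$ is in $\cP$, and it lies in the future of some $y\in M^{k+1}$ but not in $S^k$. This $y$ belongs to $\cP$ and not to $M^k$, and its path to $S^k$ contains the path from $x_{k+1}$ to $x_k$. Since $y$ is not bad and $\sum2^{-k/4}<10$, summing over $k$ shows that $\cP$ is $t$-covered. \Cox

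Given a spatial tree $T$, put {\em marks} on it by a Poisson process of intensity $\lambda\mu$. Let $T^\lambda$ be the subtree spanned by the root and the marks, with mass $1/\lambda$ at each mark. Say that $T$ is {\em $(\ee,\lambda)$-covered} if every point is joined to $T^\lambda$ by an arc whose length and label diameter are at most $\ee$.

\begin{lem}\label{tight}
For every $\ee>0$:
\begin{itemize}
\item[(a)] $\lim_{K\to\infty}\limsup_n\N_n(h>K)=0$;
\item[(b)] $\lim_{\lambda\to\infty}\limsup_n\N_n(T\text{ is not $(\ee,\lambda)$-covered})=0$;
\item[(c)] $\limsup_n\N_n(\|T\|>\ee)<\infty$;
\item[(d)] $\lim_{\delta\to0}\limsup_n\N_n(\|T\|>\ee,\ |T|<\delta)=0$.
\end{itemize}
\end{lem}

\pf If $0\in S_n\setminus S_{2n}$, then the origin lies on the path to $S_{2n}$ from a point of $M_n\setminus M_{2n}$. By (\ref{mt}) and Lemma~\ref{reach}, this has probability at most $\E D_{2n}/V(n)\le Cn/V(n)$. Since $\cP$ is finite, $0\notin S_{2^kn}$ for large $k$. Summing over the scales $2^kn$ and using $\nu>1$ gives
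\begin{equation}\label{dens}
\P(0\in S_n)\le Cn/V(n).
\end{equation}
If $0\notin S_n$ and $2^jn<h(\cP)\le2^{j+1}n$, then $\cP$ is not $2^j$-covered at scale $n$. Summing Lemma~\ref{chain} over $j\ge0$ and adding (\ref{dens}) gives $\P(h(\cP)>n)\le Cn/V(n)$. So the $\limsup$ in (a) is at most $CK^{1-\nu}$.

For (b), let $\lambda>1$ and choose $n'$ with $V(n')=V(n)/\lambda$, so that $n'/n\to\lambda^{-1/\nu}$. The marks may be taken to be $M_{n'}\cap\cP$. If $\cP$ is $t$-covered at scale $n'$ with $t=\ee(n/n')^{1/2}$, then the rescaled tree is $(\ee,\lambda)$-covered. For large $\lambda$, Lemma~\ref{chain} gives
\[
\limsup_n\N_n(h\le K,\text{ not $(\ee,\lambda)$-covered})\le C(K+1)\ee^{-16}\lambda^{1-8/\nu}.
\]
This tends to zero as $\lambda\to\infty$, and (a) removes the restriction $h\le K$.

For (c), fix a large $\lambda$. By (\ref{dens}) at scale $n'$, the $\N_n$-measure of the event that there is a mark stays bounded. A tree of mass more than $\ee$ has a mark with probability at least $1-e^{-\lambda\ee}$. A tree of height or radius more than $\ee$ either has a mark or is not $(\ee,\lambda)$-covered. Now use (b).

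For (d), take $\delta\le\min(\ee,1/(2\lambda))$. A tree with $\|T\|>\ee$ and $|T|<\delta$ has no mark with probability at least $1/2$, and is then not $(\ee,\lambda)$-covered. Use (b) again. \Cox

\section{Loop-erased branches in four or more dimensions}\label{branch}

In this section $d\ge4$ and $n\to\infty$. The idea is that whether a walk started on a tree escapes from it is decided in the first $J$ steps, where $J$ is an even integer asymptotic to $N(\log n)^{-5/6}$. The later steps produce a Brownian branch, whatever the first $J$ steps were. The definitions of the scales give
\begin{equation}\label{J}
UJ^{1-d/2}\le C(\log n)^{-1/6},\qquad J=o(n),\qquad Jn=o(V),\qquad n(\log n)^{-3/4}=o(U).
\end{equation}
By (C) when $d=4$, and trivially when $d\ge5$, $\E\capa(X[0,i])\le CUi/N$ for $J\le i\le CN$.

Call $X[0,J]$ {\em small} if its diameter is at most $(\log n)^{-1/12}r$ and its capacity is at most $(\log n)^{-1/12}U$. The Gaussian tail bound and Markov's inequality give
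\begin{equation}\label{small}
\P(X[0,J]\text{ is not small})\le C(\log n)^{-3/4}=o(U/n).
\end{equation}
So walks that are not small contribute $o(U)$ to any sum over $O(n)$ starting points. Put $\capa_i(A)=\sum_{x\in A}\P_x(X[1,i]\cap A=\emptyset)$, which decreases to $\capa(A)$ as $i\to\infty$.

\begin{lem}\label{capJ}
Fix $K$. Uniformly over sets with $|A|\le Kn$ and $\capa(A)\le KU$,
\[
\capa_{J/2}(A)=\capa(A)+o(U).
\]
\end{lem}

\pf A walk whose first return to $A$ comes after time $i$ avoids $A$ up to time $\lfloor i/2\rfloor$ and hits it at least $i/2$ steps later. By (\ref{late}) and (\ref{J}), for $i\ge J/64$,
\[
\capa_i(A)\le\capa(A)+C(\log n)^{-1/6}\capa_{\lfloor i/2\rfloor}(A).
\]
Apply this five times, starting from $i=J/2$, and bound the last term using $\capa_i(A)\le|A|$. The error is at most $CU(\log n)^{-1/6}+Cn(\log n)^{-5/6}=o(U)$. \Cox

Define the {\em defect} of a finite or infinite path $\omega$ to be
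\[
\sum_{K\ge1}2^{-K}\min\Big(1,\ \max_{i\le j\le Kn}\Big|\frac{\capa(\omega[i,j])}{U}-\frac{j-i}{n}\Big|\Big),
\]
where only indices of $\omega$ are allowed. Infinite paths will be given the topology of uniform convergence in the one-point compactification of $\R^d$.

\begin{lem}\label{future}
The path $t\mapsto\gamma_{tn}/r$ converges in law to Brownian motion, and the defect of $\gamma$ tends to zero in probability.
\end{lem}

\pf By (A) and monotonicity, $\ell_{\lfloor tn\rfloor}/N\to t$ locally uniformly in probability. Donsker's theorem gives locally uniform convergence of the path. By (\ref{late}), for fixed $R$ the probability that $X[KN,\infty)$ meets the ball of radius $Rr$ is small for large $K$, uniformly in $n$. This gives convergence at infinity.

By monotonicity of capacity, it remains to show that $\sigma=\gamma[sn,tn]$ has capacity $(t-s+o(1))U$ in probability for fixed $0<s<t$. The lower bound follows from (B) and subadditivity. For the upper bound let $\sigma'=\gamma[0,(s-\ee)n]$. Brownian motion has no double points when $d\ge4$ (Dvoretzky, Erd\H os and Kakutani 1950). So with probability tending to one, a small walk cannot join $\sigma$ to $\sigma'$. Then by (\ref{small}) and Lemma~\ref{capJ},
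\[
\capa(\sigma)+\capa(\sigma')\le\capa_J(\sigma\cup\sigma')+o(U)\le\capa(\gamma[0,tn])+o(U).
\]
Apply (B) and let $\ee\to0$. \Cox

For a walk $X$, let $\eta_j$ be the reversal of $\LE(X_j,X_{j-1},\ldots,X_0)$. It runs from $X_0$ to $X_j$.

\begin{lem}\label{newbranch}
Let $j/N\to t>0$. For each $n$, condition a SRW $X$ from $0$ to begin with an arbitrary small path $X[0,J]$. Then the rescaled path $\eta_j$ converges in law to Brownian motion run for time $t$, and its defect tends to zero in probability.
\end{lem}

\pf Let $Y_i=X_{j-i}-X_j$ for $0\le i\le j$. Then $Y[0,j-J]$ is an unconditioned SRW; continue it independently to an infinite SRW $\tilde Y$. Put $s=j-3J$. By (\ref{late}) and (\ref{J}), with probability tending to one $\tilde Y[s+J,\infty)$ misses $\tilde Y[0,s]$ and $X[2J,\infty)$ misses $X[0,J]$.

On this event $Y$ and $\tilde Y$ agree up to time $s+J$, and neither visits $Y[0,s]$ from that time on. Every vertex of $Y[0,s]$ therefore has the same last visit in both paths. Let $\tilde\gamma=\LE(\tilde Y)$, with last visit times $\tilde\ell_i$, and let $m$ be the first index with $\tilde\ell_m\ge s$. By induction on the index, $\LE(Y)$ begins with $\tilde\gamma[0,m]$. Its vertices from $\tilde\gamma_m$ on lie in $Y[s,j]$, which is a translate of $X[0,3J]$.

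The set $X[0,3J]$ has $o(n)$ points, and in probability it has diameter $o(r)$ and capacity $o(U)$. By (A), $m/n\to t$ in probability. The result follows from Lemma~\ref{future} and the reversibility of Brownian increments. \Cox

Fix $K\ge1$. Call a point of a spatial tree {\em tame} if its depth and the norm of its label are at most $K$. In the rescaled past, require also that the lattice path from it to $0$ have capacity at most $2KU$. Let $\mu_K$ be the restriction of $\mu$ to tame points.

\begin{lem}\label{moments}
For each $k\ge1$, the image of $\N_n(dT)\mu_K^{\otimes k}$ on the space of skeletons converges weakly, as a finite measure, to the image of $\N(dT)\mu_K^{\otimes k}$, where $\N$ is the Brownian measure.
\end{lem}

\pf Enlarge the skeleton to a {\em state} by recording also the rescaled future of the root, and the sum of the defects of this future and of the $k$ branches. In the limit, let the future be an independent Brownian motion and let the sum be zero. Call the resulting measures $\Lambda_{n,k}$ and $\Lambda_k$. We show by induction that $\Lambda_{n,k}\to\Lambda_k$.

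By (\ref{mt}), $\Lambda_{n,1}$ is $1/n$ times the sum over $i\le Kn$ of the laws of $\gamma$ seen from $\gamma_i$. The branch is the reversal of $\gamma[0,i]$, the future is $\gamma[i,\infty)$, and the laws are restricted to $|\gamma_i|\le Kr$ and $\capa(\gamma[0,i])\le2KU$. So the case $k=1$ follows from Lemma~\ref{future}.

Given a discrete state $s$ with $k$ branches, let $A'$ be the vertex set of its skeleton and $A$ the union of $A'$ with the future of $0$. A vertex is in $\cP$ exactly when its future enters $A$ at a point of $A'$. Apply Wilson's method to $x_{k+1}$, reverse the walk, and sum over $x_{k+1}$. This gives $\Lambda_{n,k+1}=\Lambda_{n,k}Q_n$, where
\begin{equation}\label{kernel}
Q_n(s,\cdot)=\frac1V\sum_{j\ge0}\sum_{x\in A'}\P_x\big(X[1,j]\cap A=\emptyset,\ X_j\text{ is tame},\ s\text{ extended by }\eta_j\text{ lies in }\cdot\,\big).
\end{equation}
Let $Q$ be the continuum kernel that adds a Brownian branch with tame endpoint, as in section~\ref{ground}, so that $\Lambda_{k+1}=\Lambda_kQ$.

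Tameness gives $|A'|\le k(Kn+1)$ and $\capa(A')\le2kKU$. Hence $\capa_{J/2}(A')\le CU$ by Lemma~\ref{capJ}. For $j\le J$ the inner sum in (\ref{kernel}) has mass at most $|A'|$. For $j>J$ the Markov property at time $J$ and the condition $|X_j|\le Kr$ bound its mass by $CU\min(1,(N/(j-J))^{d/2})$. Since $Jn=o(V)$ and $V\sim NU$, the total mass of $Q_n(s,\cdot)$ is bounded uniformly in $s$ and in large $n$. Moreover the terms with $j/N\notin[\ee,1/\ee]$ contribute at most $C\ee+o(1)$.

By the extended continuous mapping theorem, it now suffices to prove that $Q_n(s_n,\cdot)\to Q(s,\cdot)$ whenever $s_n\to s$, for $\Lambda_k$-almost every $s$. We may therefore assume that $s$ has defect zero and that its labels, including those on the future, are all distinct. The proof has three steps.

{\em The point of attachment.} Put $e_n(x)=\P_x(X[1,J]\cap A=\emptyset)$ for $x\in A'$. I claim that $e_n/U$, viewed as a measure on points of attachment, converges to length measure. As the defects tend to zero, Lemma~\ref{capJ} shows that for every segment $\sigma$ of a branch both $\capa(\sigma)$ and $\capa_J(\sigma)$ equal $(|\sigma|/n+o(1))U$. Since $e_n(\sigma)\le\capa_J(\sigma)$, the upper bound follows.

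For the lower bound, let $\sigma_1,\sigma,\sigma_2$ be consecutive segments with union $\sigma^+$. Suppose they converge to nondegenerate intervals containing no endpoint or branchpoint of the limit skeleton. The labels being distinct, the distance from $\sigma$ to $A\setminus\sigma^+$ is at least $cr$ for large $n$. A small walk from $\sigma$ cannot go so far. By (\ref{small}),
\begin{align*}
e_n(\sigma)&\ge\sum_{x\in\sigma}\P_x(X[1,J]\cap\sigma^+=\emptyset)-o(U)\\
&\ge\capa(\sigma^+)-\capa_J(\sigma_1)-\capa_J(\sigma_2)-o(U)=(|\sigma|/n+o(1))U.
\end{align*}
This proves the claim.

{\em Late returns.} Use the Markov property at time $J/2$ together with (\ref{small}) to get
\begin{multline*}
\sum_{x\in A'}\P_x\big(X[1,J]\cap A=\emptyset,\ X[J,N/\ee]\cap A\ne\emptyset\big)\\
\le o(U)+\capa_{J/2}(A')\sup_y\P_y(X[J/2,N/\ee]\cap A\ne\emptyset),
\end{multline*}
the supremum being over $y$ within distance $r$ of $A'$. Fix $R$. Because $s_n\to s$, the part of $A$ in the ball of radius $Rr$ is contained in $A'$ together with $O(n)$ initial steps of the future, so it has capacity $O(U)$. By (\ref{late}) and (\ref{J}) it is hit after time $J/2$ with probability $o(1)$. The probability of leaving that ball by time $N/\ee$ is small when $R$ is large. So the supremum tends to zero and the whole sum is $o(U)$.

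{\em The new branch.} Let $j/N\to t\in[\ee,1/\ee]$. By the last step and (\ref{small}), the event $X[1,j]\cap A=\emptyset$ in the inner sum of (\ref{kernel}) may be replaced by the event that $X[0,J]$ is small and $X[1,J]\cap A=\emptyset$. The error is $o(U)$ in total variation. Condition on $X[0,J]$ and apply Lemma~\ref{newbranch}, which is uniform because it holds for arbitrary sequences of small paths. Ignoring tameness, the inner sum divided by $U$ converges to the measure that attaches a Brownian branch of length $t$ and defect zero at a point chosen by length measure.

The path from the new endpoint to the root consists of at most $k+1$ segments of branches. When its depth is at most $K$, its capacity is therefore at most $(K+o(1))U$ with probability tending to one, and the capacity condition for tameness is met. The boundaries of the other two conditions are null for $Q(s,\cdot)$. Sum over $j$ by bounded convergence, using $V\sim NU$, and let $\ee\to0$. This gives $Q_n(s_n,\cdot)\to Q(s,\cdot)$. \Cox

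\section{Size and shape of the past}\label{shape}

For $d\le3$ the limit is built from the tree $\cT$ of (E). Let $\xi$ be the ray from its root. Let $\cT_t$ consist of the points whose path to infinity passes through $\xi(t)$, rooted at $\xi(t)$ and with labels shifted to vanish there. It is compact because $\cT$ has one end. Define
\begin{equation}\label{lowN}
\N f=\int_0^\infty\E\big[f(\cT_t)/|\cT_t|\,;\,|\cT_t|>0\big]\,dt.
\end{equation}
This measure is nonzero and is carried by trees of positive height and mass. Everything is now in place for the main theorem.

\begin{thm}\label{main}
For every $d\ge2$, $\N_n\to\N$ as $n\to\infty$. The limit is given by (\ref{lowN}) when $d\le3$ and is the Brownian measure when $d\ge4$.
\end{thm}

\pf Suppose first that $d\le3$. Along any sequence $n\to\infty$, couple the trees so that the convergence in (E) is almost sure. The compact sets $\cT_t$ increase with $t$, so they are continuous in Hausdorff distance and in mass except at countably many $t$. I claim that if $t>0$ is a point of continuity and $i/n\to t$, then the rescaled $\cP(\gamma_i)$ converges to $\cT_t$.

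Choose $R>t+2$ so that $\cT_{t+1}$ lies within distance $R-1$ of the root and the balls of radius $R$ converge. Embed these balls in one space, and pass to a subsequence along which $z_n=\gamma_{\lfloor Rn\rfloor}$ converges to a point $z$. Then $z\notin\cT_{t+1}$. In rescaled distances put
\[
a_n(x)=\tfrac12\big(d(o,x)+d(o,z_n)-d(x,z_n)\big),
\]
and define $a$ on $\cT$ in the same way from $z$. Then $\cP(\gamma_i)=\{a_n\le i/n\}$ and $\cT_u=\{a\le u\}$ for $u\le t+1$. Also $a_n\to a$ uniformly over corresponding points of the balls. So for $0<\ee<\min(t,1)$ and large $n$, the points of $\cP(\gamma_i)$ in the ball correspond to points of $\cT_{t+\ee}$, and the points of $\cT_{t-\ee}$ correspond to points of $\cP(\gamma_i)$. In particular the connected set $\cP(\gamma_i)$ does not reach the boundary of the ball. Since $\gamma_i\to\xi(t)$, continuity at $t$ gives the claim.

Let $f$ be bounded and continuous, and zero unless $|T|\ge\delta$ and $h\le K$. Apply (\ref{mt}) to $g=f/|T|$. By the claim and bounded convergence,
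\[
\N_nf=\frac1n\sum_{i\le Kn}\E\,g(\text{rescaled }\cP(\gamma_i))\longrightarrow\int_0^K\E\,g(\cT_t)\,dt=\N f.
\]
For a general test function $f\ge0$, multiply by continuous cutoffs in mass and height. The cutoffs are removed for $\N_n$ by Lemma~\ref{tight}(a) and (d), and for $\N$ by monotone convergence. The limit is finite by Lemma~\ref{tight}(c). This settles $d\le3$.

Now let $d\ge4$, and let $f\ge0$ be bounded, Lipschitz and zero on $\{\|T\|\le\ee_0\}$. The first task is to show that, for fixed $\lambda$,
\begin{equation}\label{marked}
\N_nf(T^\lambda)\to\N f(T^\lambda).
\end{equation}
Let $T^{\lambda,K}$ be defined like $T^\lambda$ but from the tame marks only, and let $m_K$ be the total mass of $\mu_K$. The tree spanned by $k$ given marks is a continuous function of their skeleton; write $f_k$ for the value of $f$ on it. Then
\begin{equation}\label{series}
\N_nf(T^{\lambda,K})=\sum_{k\ge1}\frac{\lambda^k}{k!}\,\N_n\Big[e^{-\lambda m_K}\int f_k\,d\mu_K^{\otimes k}\Big].
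\end{equation}
Consider the image under $m_K$ of the finite measure $(\int f_k\,d\mu_K^{\otimes k})\,\N_n$. Its $j^{th}$ moment is an integral over skeletons with $k+j$ branches, so it converges to the corresponding moment for $\N$ by Lemma~\ref{moments}. The recursive description of skeletons gives $\N(m_K^q)\le K^{2q-1}(q-1)!$, so the limit is determined by its moments. The image measures therefore converge weakly, and each term of (\ref{series}) converges. By Markov's inequality and (\ref{mt}), the terms with $k>k_0$ add up to at most $\|f\|_\infty\lambda(K+1)/k_0$. Hence (\ref{marked}) holds with $T^{\lambda,K}$ in place of $T^\lambda$.

By (\ref{mt}), the $\N_n$-measure of the event that some mark is not tame is at most
\[
\N_n(h>K)+\frac\lambda n\sum_{i\le Kn}\P\big(|\gamma_i|>Kr\text{ or }\capa(\gamma[0,i])>2KU\big).
\]
By Lemma~\ref{future} the second term tends to $\lambda\int_0^K\P(|B_t|>K)\,dt$, where $B$ is Brownian motion. With Lemma~\ref{tight}(a), the $\limsup$ of the whole expression tends to zero as $K\to\infty$. The same estimate holds under $\N$. This proves (\ref{marked}).

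The second task is to show that, for every $\ee>0$,
\begin{equation}\label{close}
\lim_{\lambda\to\infty}\limsup_n\N_n(\dist(T,T^\lambda)>6\ee)=0.
\end{equation}
If $T$ is $(\ee,\lambda)$-covered, pair each point with the nearest point of $T^\lambda$. This bounds the supremum in the definition of $\dist$ by $2\ee$. By Lemma~\ref{tight}(b), it remains to bound the Prokhorov distance by $4\ee$.

Let $G$ be the set of trees with $h\le K$ that can be partitioned into at most $q$ Borel sets of diameter at most $3\ee$. A tree with $h\le K$ that is $(\ee,\lambda_0)$-covered with at most $k_0$ marks is in $G$ once $q\ge k_0(K/\ee+1)+1$. By (\ref{first}), the event that $h\le K$ and there are more than $k_0$ marks has measure at most $\lambda_0(K+1)/k_0$. So by Lemma~\ref{tight}(a) and (b), $\limsup_n\N_n(G^c)$ can be made as small as desired by choosing $K,\lambda_0,k_0,q$ in turn.

For $T\in G$, the Prokhorov distance between the measures of $T$ and $T^\lambda$ is at most $3\ee+Z$, where $Z$ is the sum over the parts of the absolute difference of the two masses. Given $T$, the mean of $Z^2$ is at most $q|T|/\lambda$. Thus (\ref{first}) gives $\N_n(G,\,Z>\ee)\le q(K+1)/(\lambda\ee^2)$, and (\ref{close}) follows.

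The same argument proves (\ref{close}) for $\N$. The analogue of Lemma~\ref{tight}(b) holds there by dominated convergence, because $\mu$ has full support, trees with $\|T\|\le\ee/2$ are always covered, and the others have finite measure. Finally, for small $\ee$,
\[
\N_n|f(T)-f(T^\lambda)|\le\|f\|_\infty\,\N_n(\dist(T,T^\lambda)>6\ee)+6\ee\,\mathrm{Lip}(f)\,\N_n(\|T\|>\ee_0/2),
\]
and likewise for $\N$. Combine (\ref{marked}), (\ref{close}) and Lemma~\ref{tight}(c), letting $n\to\infty$, then $\lambda\to\infty$, then $\ee\to0$. \Cox

\begin{thm}\label{asymp}
The asymptotics (\ref{low}) hold for $d=2,3$, and (\ref{high}) hold for $d\ge4$. Moreover, in every dimension $d\ge2$,
\[
\P(h(\cP)=j)\sim(\nu-1)\,j^{-1}\,\P(h(\cP)>j),
\]
where $\nu=d/\beta$ for $d\le3$ and $\nu=2$ for $d\ge4$.
\end{thm}

\pf By Theorem~\ref{main}, for all but countably many $u>0$,
\[
\frac Vn\P(h(\cP)>un)\to\N(h>u),\qquad\frac Vn\P(|\cP|>uV)\to\N(|T|>u),
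\]
\[
\frac Vn\P(\rad(\cP)>ur)\to\N(\rad>u),
\]
and the limits are finite. For $d\le3$ the first two limits are positive when $u$ is small. So is the third, because $|\cP|\le(2\rad(\cP)+1)^d$. Fix such a $u$ and substitute $V/n=n^{d/\beta-1}$ to get (\ref{low}).

For $d\ge4$ take $u=1$, and use (\ref{tails}) and $n/V=\alpha L(n)^{1/3}/(\kappa n)$. Setting $t=n$ gives the first formula of (\ref{high}). Setting $t=V$ gives $n/V\sim(\alpha/\kappa)^{1/2}L(\sqrt t)^{1/6}t^{-1/2}$, and setting $t=r$ gives $n/V\sim L(t^2)^{2/3}/(\kappa t^2)$. These are the other two.

If $\cP$ has height $j+1$, then some vertex of depth one has a past of height $j$. By (\ref{mt}), $\P(h(\cP)=j)$ is nonincreasing in $j$. Its tail is regularly varying with index $1-\nu$, so the last assertion follows from the monotone density theorem. \Cox

The final theorem describes the infinite components.

\begin{thm}\label{component}
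For every $d\ge4$, the rescaled component of the origin, rooted at the origin, converges in law for the local metric to the infinite Brownian tree ${\cal K}$.
\end{thm}

\pf Let $g$ be bounded and Lipschitz for the local metric, and let $\psi$ be a continuous probability density supported on $[K,K+1]$, where $K\ge1$. Write $(T,x)$ for $T$ rooted at $x$, with labels shifted to vanish there. Put
\[
f(T)=\int\psi(d(o,x))\,g(T,x)\,\mu(dx),\qquad f_1(T)=\int\psi(d(o,x))\,\mu(dx).
\]
Both functions are continuous and vanish when $h<K$, and $|f|\le\|g\|_\infty f_1$. By (\ref{mt}), $\N_nf_1=n^{-1}\sum_i\psi(i/n)\to1=\N f_1$. Together with Theorem~\ref{main} this makes $f_1$ uniformly integrable, so $\N_nf\to\N f$.

By (\ref{mt}) again, $\N_nf=n^{-1}\sum_i\psi(i/n)\,\E g(\cP(\gamma_i),0)$, the trees being rescaled. The tree $\cP(\gamma_i)$ contains every point of the component within tree distance $i$ of the origin. So $\N_nf$ is within $Ce^{-K}+o(1)$ of the expectation of $g$ on the rescaled component. By the third property of the Brownian measure, $\N f$ is likewise within $Ce^{-K}$ of $\E g({\cal K})$. Let $n\to\infty$ and then $K\to\infty$. \Cox

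\section*{References}
{\small\parindent=0pt\parskip=3pt

Angel, O., Croydon, D., Hern\'andez-Torres, S. and Shiraishi, D. (2021). Scaling limits of the three-dimensional uniform spanning tree and associated random walk. {\em Ann. Probab.} {\bf 49}.

Asselah, A., Schapira, B. and Sousi, P. (2019). Capacity of the range of random walk on $\Z^4$. {\em Ann. Probab.} {\bf 47}.

Barlow, M., Croydon, D. and Kumagai, T. (2017). Subsequential scaling limits of simple random walk on the two-dimensional uniform spanning tree. {\em Ann. Probab.} {\bf 45}.

Barlow, M., Croydon, D. and Kumagai, T. (2021). Quenched and averaged tails of the heat kernel of the two-dimensional uniform spanning tree. arXiv:2104.03462.

Barlow, M. and Masson, R. (2010). Exponential tail bounds for loop-erased random walk in two dimensions. {\em Ann. Probab.} {\bf 38}.

Benjamini, I., Lyons, R., Peres, Y. and Schramm, O. (2001). Uniform spanning forests. {\em Ann. Probab.} {\bf 29}.

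Bhupatiraju, S., Hanson, J. and J\'arai, A. (2017). Inequalities for critical exponents in $d$-dimensional sandpiles. {\em Electron. J. Probab.} {\bf 22}.

Dvoretzky, A., Erd\H os, P. and Kakutani, S. (1950). Double points of paths of Brownian motion in $n$-space. {\em Acta Sci. Math. Szeged} {\bf 12}.

Hern\'andez-Torres, S., Li, X. and Shiraishi, D. (2024). Sharp one-point estimates and Minkowski content for the scaling limit of three-dimensional loop-erased random walk. arXiv:2403.07256.

van der Hofstad, R. (2006). Infinite canonical super-Brownian motion and scaling limits. {\em Comm. Math. Phys.} {\bf 265}.

Holden, N. and Sun, X. (2018). SLE as a mating of trees in Euclidean geometry. {\em Comm. Math. Phys.} {\bf 364}.

Hutchcroft, T. (2020). Universality of high-dimensional spanning forests and sandpiles. {\em Probab. Theory Related Fields} {\bf 176}.

Hutchcroft, T. and Sousi, P. (2023). Logarithmic corrections to scaling in the four-dimensional uniform spanning tree. {\em Comm. Math. Phys.} {\bf 401}.

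Lawler, G. (1991). {\em Intersections of Random Walks}. Birkh\"auser.

Lawler, G. (1995). The logarithmic correction for loop-erased walk in four dimensions. {\em J. Fourier Anal. Appl.}, Kahane special issue.

Lawler, G. (2014). The probability that planar loop-erased random walk uses a given edge. {\em Electron. Commun. Probab.} {\bf 19}.

Lawler, G., Sun, X. and Wu, W. (2019). Four-dimensional loop-erased random walk. {\em Ann. Probab.} {\bf 47}.

Le Gall, J.-F. (1999). {\em Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser.

Li, X., Liu, R. and Shiraishi, D. (2026). Tail exponents of the three-dimensional uniform spanning tree and Abelian sandpile. arXiv:2605.19419.

Li, X. and Shiraishi, D. (2019). One-point function estimates for loop-erased random walk in three dimensions. {\em Electron. J. Probab.} {\bf 24}.

Liu, R. (2026). Local scaling limit of the four-dimensional uniform spanning tree. arXiv:2611.03582.

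Lyons, R., Morris, B. and Schramm, O. (2008). Ends in uniform spanning forests. {\em Electron. J. Probab.} {\bf 13}.

Lyons, R., Peres, Y. and Schramm, O. (2003). Markov chain intersections and the loop-erased walk. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 39}.

Markering, M. (2026). Capacity of loop-erased random walk. arXiv:2411.13505.

Pemantle, R. (1991). Choosing a spanning tree for the integer lattice uniformly. {\em Ann. Probab.} {\bf 19}.

Peres, Y. and Revelle, D. (2004). Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs. Preprint.

Schramm, O. (2000). Scaling limits of loop-erased random walks and uniform spanning trees. {\em Israel J. Math.} {\bf 118}.

Schweinsberg, J. (2009). The loop-erased random walk and the uniform spanning tree on the four-dimensional discrete torus. {\em Probab. Theory Related Fields} {\bf 144}.

Shiraishi, D. (2018). Growth exponent for loop-erased random walk in three dimensions. {\em Ann. Probab.} {\bf 46}.

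Sun, X. and Wu, W. (2013). Uniform spanning forests and the bi-Laplacian Gaussian field. arXiv:1312.0059.

Wilson, D. (1996). Generating random spanning trees more quickly than the cover time. {\em Proc. 28th ACM Symposium on Theory of Computing}.

}
\end{document}
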